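# Higher rank instantons and unitary representations of 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge2$, the group of a non-trivial knot in an integer homology sphere has a non-abelian $SU(N)$ representation in which the eigenvalues of a meridian are equally spaced on the unit circle. This answers a question of Daemi and Xie; the answer was known when $N$ is divisible by 2 or 3. We also show that a principal bundle with compact connected semisimple structure group over a closed oriented 3-manifold admits a flat connection if and only if it is trivial on every embedded 2-sphere. Both results come from non-vanishing theorems for $U(N)$ instanton invariants in every rank. Finally, we determine when the representations counted by Boden and Harper exist, and prove their linking number conjecture up to sign.

## 1. Introduction

Fix $N\ge 2$ and put $\zeta=\exp(2\pi i/N)$. Let $\mathcal C_N\subset SU(N)$ be the conjugacy class with characteristic polynomial $t^N+(-1)^N$. All manifolds are smooth and oriented.

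Boden and Harper [BH] defined a signed count $h_{N,a}(L)$ of projective representations of a link group with meridians in $\mathcal C_N$. They asked for its value, and for its relation to the higher rank instanton homology of Kronheimer and Mrowka [KM3]. Behind these questions lies an existence problem. A signed count can vanish even when representations exist, so one wants the Floer homology itself to be non-zero.

### Previous results

For $N=2$, Kronheimer and Mrowka proved that instanton homology is non-zero for taut sutured manifolds, and that non-trivial knots have non-abelian representations with meridian in $\mathcal C_2$ [KM2]. They also proved that every $SO(3)$ bundle over an irreducible closed 3-manifold is flat [KM1, Theorem 3].

Daemi and Xie asked whether the statement about knots holds for all $N$, and constructed a sutured theory for $N=3$ [DX]. Daemi, Iida and Scaduto then proved the $N=3$ analogues of all three results [DIS]. For a knot with non-trivial Alexander polynomial, the answer was also known to be positive for infinitely many $N$ (see [DX, §1.1]).

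The sutured theories rest on a computation of eigenvalues in the Floer homology of $S^1\times\Sigma_g$, due to Muñoz [Mu] for $N=2$ and to [DX, DIS] for $N=3$. To my knowledge no such computation exists for $N\geq4$.

### New results

**Theorem A.** *Let $K$ be a non-trivial knot in an integer homology 3-sphere $Y$. For every $N\ge2$ there is a homomorphism $\pi_1(Y\setminus K)\to SU(N)$ with non-abelian image that sends a meridian into $\mathcal C_N$.*

This answers [DX, Question 1.1] in full. As explained there, it gives an instanton proof of the Smith conjecture for diffeomorphisms of every order.

**Theorem B.** *Let $G$ be a compact connected semisimple Lie group and $Y$ a closed 3-manifold. A principal $G$-bundle over $Y$ admits a flat connection if and only if it is trivial over every embedded 2-sphere.*

Write $I(Y,w)$ for $U(N)$ instanton homology. Closures of sutured manifolds are recalled in §6.

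**Theorem C.** *Let $(Y,R)$ be a closure of a taut balanced sutured manifold. If $w\cdot R$ is coprime to $N$, then $I(Y,w)\neq0$. More precisely, the summand $e_RI(Y,w)$ defined in §4 is non-zero.*

Let $L=\ell_1\cup\dots\cup\ell_n\subset S^3$ be a link, and let $a_1,\dots,a_n\in\mathbb Z/N$ have sum zero. Say that a homomorphism $\pi_1(S^3\setminus L)\to PU(N)$ *has labels $a$* if meridians map into the image of $\mathcal C_N$ and the obstruction to an $SU(N)$ lift has value $a_i$ on the $i$th boundary torus. For allowable labels, these are the representations counted in [BH].

**Theorem D.** *(i) A representation with labels $a$ exists if and only if, for every 2-sphere disjoint from $L$, the labels on each side sum to zero.*

*(ii) If $n=2$ and $a$ is allowable, then $h_{N,a}(L)=\pm\operatorname{lk}(\ell_1,\ell_2)^{N-1}$.*

Part (i) is the converse of [BH, Proposition 4.6]. Part (ii) is [BH, Conjecture 4.7] up to sign. For $N=2$ it is due to Harper and Saveliev [HS], and the sign is then negative in their conventions [BHe].

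### Method

We compute no eigenvalues. In place of the top eigenspace, we use the summand of Floer homology on which Lefschetz cobordisms are invertible (§4). This summand is non-zero because certain Lefschetz fibrations with *closed* fibres are Stein, and Stein surfaces have non-zero relative invariants (§3). In place of the adjunction inequality, we compare two surfaces by reflecting in a $(-2)$-sphere (§5).

Several ideas come from earlier work. Lefschetz cobordisms are used in this way on extremal summands in [OS] and [DIS]; see also [Si]. Embedding Stein domains in projective surfaces to study their gauge theory goes back to Lisca and Matić [LM], and a rank two relative of Theorem 3.1 is in [BS]. The double-curve sum in §6 follows [KM2].

We do not prove that $e_RI(Y,w)$ is independent of the closure, and the representations in Theorem A may be reducible.

## 2. The gauge theory that we use

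The letter $w$ denotes a Hermitian line bundle, written additively and identified with a Poincaré dual cycle. On a 4-manifold $W$, the notation $w+S$ with $S\in H_2(W;\mathbb Z)$ means that $w$ is changed in the interior of $W$.

We use four facts, valid for every $N$. The first three are from [Kr], [KM3] and [DX, §§2–3]; see also the summary in [DIS, §2].

**(F1) Floer groups.** A closed connected pair $(Y,w)$ is *admissible* if $w\cdot R$ is coprime to $N$ for some closed surface $R$. It then has a finite-dimensional complex Floer group $I(Y,w)$ with a relative $\mathbb Z/4N$ grading. The critical points are the projectively flat connections with fixed determinant on $w\oplus\mathbb C^{N-1}$, modulo determinant-one gauge transformations. If there are $n\ge0$ critical points, all non-degenerate, then $\dim I(Y,w)\le n$.

**(F2) Cobordism maps.** A connected cobordism $(W,w)$ with admissible boundary components induces maps $I(W,w,a)$ from the tensor product of the incoming groups to the outgoing group. Here $a$ is a graded-commutative polynomial in symbols $x_{(r)}$, where $2\le r\le N$ and $x\in H_i(W;\mathbb C)$ with $i\le2$. These symbols are linear in $x$. We omit $a$ when $a=1$.

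The maps are natural under diffeomorphisms and compose under gluing along a boundary component. If the glued manifold $X$ is closed and $b^+(X)>1$, the result is the $U(N)$ Donaldson invariant $D_{X,w}(a)$, up to a non-zero constant. For even $N$ an overall sign is fixed by a homology orientation of $W$, which is chosen independently of $w$ and $a$.

The cylinder gives graded-commuting operators on $I(Y,w)$:
$$\mu_r(x)=I([0,1]\times Y,w,x_{(r)}),\qquad \varepsilon(S)=I([0,1]\times Y,w+S).$$
Their degrees are $2r-i$ and $-4\,w\cdot S$, and $\varepsilon(S+S')=\varepsilon(S)\varepsilon(S')$. Dualising connections gives an isomorphism $I(Y,w)\cong I(Y,-w)$ that carries $\mu_r(x)$ to $(-1)^r\mu_r(x)$ and $\varepsilon(S)$ to $\pm\varepsilon(-S)$.

**(F3) The ring of a surface.** Let $\Sigma$ have genus $g\ge1$, and let $L\to\Sigma$ have degree $d$ coprime to $N$. The pair of pants makes $V=V_{g,d}=I(S^1\times\Sigma,L)$ a graded-commutative algebra with unit $I(D^2\times\Sigma,L)$.

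This algebra is spanned by the elements $I(D^2\times\Sigma,L+j\Sigma,a)$. Equivalently, it is generated by the even elements
$$\alpha_r=\mu_r(\Sigma)1,\qquad \beta_r=\mu_r(\mathrm{pt})1,\qquad \varepsilon=\varepsilon(\Sigma)1$$
and the odd elements $\mu_r(\gamma)1$ for $\gamma\in H_1(\Sigma)$. One has $\varepsilon^N=1$, and the gluing pairing on $V$ is non-degenerate.

**(F4) Projective surfaces** [DX, Theorem 2.19]. Let $X$ be a simply connected complex projective surface with $p_g>0$. Let $h$ be very ample, and let $w$ be a holomorphic line bundle with $w\cdot h$ coprime to $N$. Then $D_{X,w}(h_{(2)}^k)\neq0$ for some $k$.

Suppose that $R\subset Y$ is a surface with an identification $(R,w|_R)\cong(\Sigma,L)$. Deleting a neighbourhood of $\{\frac12\}\times R$ from $[0,1]\times Y$ gives a cobordism which makes $I(Y,w)$ a $V$-module. By (F2), a polynomial in $\alpha_r,\beta_r,\varepsilon$ acts as the same polynomial in $\mu_r(R),\mu_r(\mathrm{pt}),\varepsilon(R)$.

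Let $V^0\subset V$ be the subalgebra generated by $\alpha_r,\beta_r,\varepsilon$. The odd generators generate a nilpotent ideal, and idempotents lift uniquely modulo such an ideal. Hence **every idempotent of $V$ lies in $V^0$**.

## 3. Stein surfaces

**Theorem 3.1.** *Let $\Omega$ be a connected Stein surface with a line bundle $w$. Let $W\subset\Omega$ be a compact connected submanifold of codimension zero such that $(\partial W,w)$ is connected and admissible. Then $I(W,w)\neq0$.*

*Proof.* We embed $W$ in a projective surface so that a very ample class vanishes on $W$. The facts about Stein manifolds used below can be found in [Fo].

Embed $\Omega$ as a closed submanifold of $\mathbb C^n$, and put $\kappa=-c_1(T\Omega)$. Every class in $H^2(\Omega;\mathbb Z)$ comes from a holomorphic line bundle generated by finitely many sections. So for some $l\geq1$ there is a holomorphic map
$$f:\Omega\to \mathbb P:=(\mathbb{CP}^l)^4$$
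pulling the four hyperplane classes $h_1,\dots,h_4$ back to $w,-w,\kappa,-\kappa$.

The graph $\Gamma\subset\mathbb C^n\times\mathbb P$ of $f$ has codimension $q=n+4l-2$, and its normal bundle $\nu$ has $c_1(\nu)=\kappa$. Put
$$\mathcal E=\mathcal O(1,1,2,1)\oplus\mathcal O(1,1,1,1)^{\oplus(q-1)}.$$
Then $\mathcal E|_\Gamma$ and $\nu$ have the same rank and first Chern class. Since $\Omega$ has the homotopy type of a 2-complex, they are topologically isomorphic. By the Oka–Grauert principle they are holomorphically isomorphic. Regard an isomorphism $\nu\to\mathcal E|_\Gamma$ as a section of $\mathcal I\mathcal E/\mathcal I^2\mathcal E$, where $\mathcal I$ is the ideal sheaf of $\Gamma$.

Let $p$ be the projection to $\mathbb C^n$, and consider the map of coherent sheaves
$$\mathcal O_{\mathbb C^n}\otimes H^0(\mathbb P,\mathcal E)\longrightarrow p_*(\mathcal E/\mathcal I^2\mathcal E).$$
The fibre of the target at $x\in\Omega$ is the space of 1-jets of $\mathcal E\to\mathbb P$ at $f(x)$. The summands of $\mathcal E$ are very ample, so the map is onto by Nakayama's lemma. By Cartan's Theorem B it is onto on global sections. Thus $\mathcal E$ has a holomorphic section over $\mathbb C^n\times\mathbb P$ that vanishes transversally along $\Gamma$.

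The coefficients of this section are entire functions. Approximate them on a large ball by generic polynomials of large degree $m$. This gives a section of $\mathcal O(m)\boxtimes\mathcal E$ on $\mathbb{CP}^n\times\mathbb P$. By Bertini and Lefschetz, its zero set $X_0$ is a smooth simply connected surface. By adjunction its canonical bundle is very ample, so $p_g(X_0)>0$.

By transversality, $X_0\cap(\mathbb C^n\times\mathbb P)$ contains a $C^1$-small perturbation of $W$, with the same orientation. Let $h_0$ be the hyperplane class of $\mathbb{CP}^n$. On this copy of $W$, the class $h_1$ restricts to $w$, and the very ample class $H=h_0+h_1+\dots+h_4$ restricts to zero.

Blow up a point outside $W$ to obtain $X$, with exceptional class $E$. Put $h=2NH-E$ and $w_X=h_1+E$. Then $h$ is very ample and $w_X\cdot h\equiv1\pmod N$. Since $h|_W=0$, the class $h$ is represented by a surface in $W'=X\setminus\operatorname{int}W$. By (F4) and (F2),
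$$I(W',w_X,h_{(2)}^k)\big(I(W,w)\big)\ne0$$
for some $k$. ∎

## 4. The Lefschetz idempotent

Fix $(\Sigma,L)$ of genus $g\ge2$ and degree $d$ coprime to $N$. Let $\mathcal G$ be the group of isotopy classes of automorphisms of $L$ that cover orientation-preserving diffeomorphisms of $\Sigma$.

A *marked curve* is a non-separating simple closed curve $c$ with a homotopy class of trivialisation of $L|_c$. The trivialisation lifts the positive Dehn twist about $c$ to an element of $\mathcal G$, which we call a *twist*. We need two elementary observations.

* The group $\mathcal G$ acts transitively on marked curves, because a gauge transformation can have any degree on $c$. So all twists are conjugate.
* Twists generate $\mathcal G$. Indeed, their images generate the mapping class group, and changing the trivialisation by one unit changes the twist by a gauge transformation Poincaré dual to $c$.

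Let $R\subset Y$ with $(R,w|_R)\cong(\Sigma,L)$, and let $c\subset R$ be a marked curve. Attach a 2-handle to $[0,1]\times Y$ along a push-off of $c$, with framing one less than the surface framing. Extend $w$ over the handle using the marking; every extension arises from some marking. We call the result a *Lefschetz cobordism* for $R$. Its outgoing end is $(Y,w)$ cut along a parallel copy of $R$ and reglued by the twist. The cobordism is equally determined by its outgoing end and the marked curve.

Take a Lefschetz cobordism with outgoing end $(S^1\times\Sigma,L)$, and let $J\subset V$ be the image of its map. This map intertwines the operators generating $V$, up to sign, so $J$ is an ideal. The ideals of different marked curves are related by the action of $\mathcal G$ on $V$. That action extends over $D^2\times\Sigma$, so it fixes the elements of $V^0$ up to sign. Hence $J\cap V^0$ is independent of the marked curve.

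**Definition.** Let $e=e_{g,d}\in V^0$ be the largest idempotent in $J$. For a connected surface $R\subset Y$ of genus $g$ with $w\cdot R=d$, let $e_R$ denote the action of $e$ on $I(Y,w)$.

Thus there is a polynomial $p_{g,d}$, independent of $Y$, such that
$$e_R=p_{g,d}\big(\mu_r(R),\ \mu_r(\mathrm{pt}),\ \varepsilon(R)\big).\tag{1}$$

**Proposition 4.1.** *A Lefschetz cobordism $W:(Y,w)\to(Y',w')$ for $R$ induces an isomorphism $e_RI(Y,w)\to e_RI(Y',w')$.*

*Proof.* By (1), the map $I(W)$ commutes with $e_R$.

Let $Q=[0,1]\times[-1,1]$, so that $Q\times R\subset[0,1]\times Y$. The cobordism $W$ is obtained from the cylinder by replacing $Q\times R$ with a Lefschetz fibration over $Q$ with one critical point. The fibration and its line bundle are trivialised off a slit from the critical value to the outgoing edge. Across the slit they are glued by the twist $\tau$.

Similarly, modify $[0,1]\times Y'$ by deleting a disc from $Q$ and gluing by $\tau^{-1}$ across a slit from the hole to the outgoing edge. This gives a cobordism $C:T\sqcup Y'\to Y$, where $T$ is the mapping torus over the boundary of the hole.

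In $C\circ W$ the two gluings cancel, except along an arc from the critical value to the hole. Over a disc surrounding this arc and the hole lies a Lefschetz cobordism $W_0:T\to S^1\times\Sigma$. The rest of $C\circ W$ is the cobordism defining the action of $V$. Choose $v\in I(T)$ with $I(W_0)v=e$. Then
$$I(C)\big(v\otimes I(W)y\big)=\pm e_Ry\qquad\text{for all }y\in I(Y,w).$$
So $I(W)$ is injective on $e_RI(Y,w)$. The composite $W\circ C$ has the same description, which shows that the image of $I(W)$ contains $e_RI(Y',w')$. ∎

**Corollary 4.2.**

1. *Cutting along $R$ and regluing by an element of $\mathcal G$ does not change the $V$-module $e_RI(Y,w)$, up to Koszul signs.*
2. *If $R$ is a fibre of a fibration $Y\to S^1$, then $e_RI(Y,w)$ is free of rank one over $eV$.*
3. *If $R$ is obtained from another surface by adding a trivial handle in a ball, then $e_R=0$.*

*Proof.* Part 1 holds because twists generate $\mathcal G$, and part 2 follows from it. In part 3, the surface $R$ has a compressing disc with non-separating boundary on each side. Reglue so that the two discs form a sphere on which $w$ has degree 1. There are then no projectively flat connections, so the Floer group vanishes. ∎

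The next proposition shows that the definition is not vacuous.

**Proposition 4.3.** *If $g\ge3$, then $e_{g,d}\neq0$. Moreover, the inverse of a twist is a product of twists.*

*Proof.* Let $E$ be an elliptic curve with linear coordinate $\xi$, and let $\mathcal L\to E$ have degree $g-1$. Choose generic sections $f_0,f_1$ of the very ample bundle $\mathcal L^2$. The equation
$$y^2=f_0(\xi)+u^2f_1(\xi)$$
defines a smooth double cover of $\mathbb{CP}^1\times E$. Projection to $u$ is a Lefschetz fibration of genus $g$, with smooth fibres over $0$ and $\infty$. It has singular fibres, because $f_0/f_1$ has critical points. They are irreducible, because their branch divisors contain simple points. A zero of $f_1$ gives a section. Let $w$ be $d$ times this section.

Choose a closed disc $D\subset\mathbb C^*$ with all the critical values in its interior. Trivialise the fibration and $w$ over the complementary disc. The part over $D$ then has boundary $(S^1\times\Sigma,L)$. So a non-empty product of twists equals $1$. Since twists are conjugate, this proves the second assertion.

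Let $z\in V$ be the relative invariant of the part over $D$. This manifold ends with a Lefschetz cobordism, so $z\in J$ for some marked curve. It suffices to show that $z$ is not nilpotent, since $zV$ then contains a non-zero idempotent.

Pull back the fibration and $w$ by $u\mapsto u^m$. The preimage of $D$ consists of $m$ disjoint discs, and everything is trivialised outside them. So the part over a large closed disc has relative invariant $\pm z^m$. By Theorem 3.1, it is enough to give the part $\Omega$ over a large open disc $\{|u|<\rho\}$ a Stein structure inducing its orientation.

The manifold $\Omega$ is a double cover of $U=\{|u|<\rho\}\times E$, branched along the smooth curve
$$\mathcal B=\{f_0+u^{2m}f_1=0\}\subset\mathbb C\times E.$$
For large $\rho$, this curve is transverse to $\{|u|=\rho\}$.

For $s>0$, give $\mathbb C\times E$ the complex structure $J_s$ with local holomorphic coordinates $(u',\xi)$, where $u'=u+s\bar\xi$. (This is Serre's example of a Stein affine bundle over an elliptic curve.) The function
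$$|u|^2=|u'|^2+s^2|\xi|^2-2s\operatorname{Re}(u'\xi)$$
is strictly plurisubharmonic, so $(U,J_s)$ is Stein.

The curve $\mathcal B$ has no compact component. Hence there is a smooth function $v$ on $\mathcal B$ with $\bar\partial v=d\bar\xi|_{\mathcal B}$. The map
$$\mathcal B\to\mathbb C\times E,\qquad b\mapsto\big(u(b)-s\,v(b),\ \xi(b)\big)$$
is $J_s$-holomorphic, because $u-sv+s\bar\xi$ is holomorphic on $\mathcal B$.

Restrict this map to $\mathcal B\cap\{|u|\le\rho+1\}$. For small $s$ it is $C^1$-close to the inclusion. Its image then meets $U$ in a closed complex curve $\mathcal B_s$, and $(U,\mathcal B_s)$ is isotopic to $(U,\mathcal B\cap U)$. Thus $\Omega$ is diffeomorphic to a double cover of $(U,J_s)$ branched along $\mathcal B_s$. A complex manifold that is finite over a Stein manifold is Stein. ∎

## 5. Comparing two surfaces

**Proposition 5.1.** *Let $R,F\subset Y$ be closed connected surfaces of genera $g\ge2$ and $k(g-1)+1$, where $k\ge2$. Suppose that $w\cdot R=d$ and $w\cdot F=kd$, with $kd$ coprime to $N$. Suppose also that $R=P\cup A$, where $A$ is a non-separating annulus and $P$ is an oriented subsurface of $F$ with connected complement. Then*
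$$e_Re_F=e_F\quad\text{on }I(Y,w).$$

*Proof.* We show that $e_Re_F$ is the action of an element of the ring of $F$ that depends only on $(g,k,d)$. We then identify this element in one example.

*Step 1: choices independent of $Y$.* Write $\partial P=c_0\cup c_1$. Both curves are non-separating in $F$. Trivialise $w$ over $A$. Relative to the resulting trivialisation on $\partial P$, the degree of $w$ is $d$ on $P$ and $(k-1)d$ on $F\setminus P$. So $(F,P,w|_F)$, with this trivialisation, is isomorphic to a model $(\Sigma,P,L)$ depending only on $(g,k,d)$. Let $V$ and $e$ be the ring and idempotent of $(\Sigma,L)$.

By Proposition 4.3 there is a product of twists equal to $1$ whose first three curves are $c_0,c_0,c_1$. Let $X\to D^2$ be the corresponding Lefschetz fibration, with boundary identified with $(S^1\times\Sigma,L)$. Let $\Delta_0,\Delta_0',\Delta_1$ be the first three thimbles, with boundaries in a reference fibre. Capping $P$ with $\Delta_0$ and $\Delta_1$ gives a class $\hat P\in H_2(X)$.

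For any extension $w'$ of $L$ over $X$, write $z(w',a)=I(X,w',a)\in V$. The pair $(X,w')$ is built from $D^2\times\Sigma$ by Lefschetz cobordisms. By Proposition 4.1, $e\,z(w')$ is therefore a unit of $eV$.

*Step 2: a sphere.* Form $W$ from $[0,1]\times Y$ by replacing a neighbourhood of $\{\frac12\}\times F$ with $X$. Arrange that the reference fibre is $\{\frac12-\delta\}\times F$. Each $w'$ extends over $W$ by $w$, and $I(W,w',a)$ is the action of $z(w',a)$ whenever $a$ is supported in $X$.

Consider the embedded sphere
$$\sigma=\big(\{\tfrac14\}\times A\big)\cup\big([\tfrac14,\tfrac12-\delta]\times\partial A\big)\cup\Delta_0\cup\Delta_1 .$$
The normal to $R$ in $Y$ is a nowhere zero normal field on the first two pieces. Along $\partial A$ it is also the normal to $F$, and each thimble has relative Euler number $-1$ for this framing. Hence
$$\sigma\cdot\sigma=-2,\qquad [R]=\sigma+\hat P\quad\text{in }H_2(W).$$

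Since $w$ is trivialised on $A$, the number $w'\cdot\sigma$ is computed on the thimbles and is independent of $Y$. The class $\Delta_0-\Delta_0'\in H_2(X)$ has intersection $\pm1$ with $\sigma$. Adding multiples of it, we choose extensions $w_0,w_1$, independent of $Y$, with $w_j\cdot\sigma=j$.

*Step 3: reflection.* The Dehn twist about $\sigma$ is a diffeomorphism of $W$ supported near $\sigma$. It sends $\sigma$ to $-\sigma$ and $w'$ to $w'+(w'\cdot\sigma)\sigma$. It preserves the homology orientation, since it acts trivially on $H^1$ and on $\sigma^\perp$. Therefore
$$I(W,w_0,\sigma_{(r)})=0,\qquad I(W,w_1)=I(W,w_1+\sigma).$$
Substituting $\sigma=[R]-\hat P$ gives two identities of operators on $I(Y,w)$:
$$z(w_0)\,\mu_r(R)=z(w_0,\hat P_{(r)}),\qquad z(w_1)=z(w_1-\hat P)\,\varepsilon(R).$$

On $e_FI(Y,w)$ we may divide by $z(w_0)$ and by $z(w_1-\hat P)$. So on this summand $\mu_r(R)$ and $\varepsilon(R)$ act as elements of $eV$ that are independent of $Y$. The same is true of $\mu_r(\mathrm{pt})$. By (1), there is an element $\Phi\in eV$, depending only on $(g,k,d)$, whose action on $I(Y,w)$ is $e_Re_F$.

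*Step 4: the example.* Take $Y=S^1\times R$, with $w$ pulled back from $R$. Let $f:R\to S^1=\mathbb R/\mathbb Z$ vanish on $P$ and wind once across $A$. The surface
$$F=\{(\theta,x):k\theta=f(x)\}$$
satisfies the hypotheses together with $\{0\}\times R$, and it is a fibre of a fibration of $Y$.

Here $I(Y,w)=V_{g,d}$. The projection $e_F$ commutes with the operators generating this ring, so it is multiplication by an idempotent $e'\in V_{g,d}$.

Choose a non-separating curve in $P$, and consider a Lefschetz cobordism along it that ends at $Y$. This is a Lefschetz cobordism for both $R$ and $F$. By Proposition 4.1 for $F$, its image contains $e'$. By the definition of $e_{g,d}$ as the largest idempotent in that image, $e_{g,d}\,e'=e'$. So $e_Re_F=e_F$ in this example.

By Corollary 4.2(2), the ring $eV$ acts faithfully on $e_FI(Y,w)$. Hence $\Phi=e$, which proves the proposition for every $Y$. ∎

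## 6. Sutured manifolds: proof of Theorem C

We use the terminology of [Ga, Ju]. A sutured manifold $(M,\gamma)$ is *balanced* if it has no closed components, every boundary component contains a suture, and $\chi(R_+)=\chi(R_-)$.

Let $B$ be a connected surface of positive genus whose boundary is identified with the sutures. Gluing along the suture annuli gives
$$\hat M=M\cup(B\times[-1,1]).$$
Its boundary consists of two connected surfaces $\hat R_\pm$ of equal genus, which we require to be at least 2. Identifying them gives a *closure* $(Y,R)$ with *auxiliary surface* $B$.

We use Gabai's hierarchy theorem [Ga, Theorem 4.2], in the form given by [Ju, Theorem 8.2 and Lemma 4.5]:

> A taut balanced sutured manifold can be reduced to a product by finitely many decompositions, through balanced sutured manifolds, along *good* surfaces. A good surface has no closed components, and each of its boundary components meets both $R_+$ and $R_-$.

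Call $M$ *stably non-vanishing* if $e_RI(Y,w)\ne0$ for all closures whose auxiliary surface has sufficiently large genus, and for all $w$ with $w\cdot R$ coprime to $N$.

A *product extension* of $M$ is a sutured manifold $M\cup(B'\times[-1,1])$, where the sutures of $M$ are identified with some of the components of $\partial B'$. We require every component of $B'$ to have a boundary circle left free. The free circles are the new sutures.

**Lemma 6.1.** *Let $(Y,R)$ be a closure with cut-open manifold $\hat M$, and let $d=w\cdot R$ be coprime to $N$. Let $S\subset\hat M$ be a properly embedded oriented surface such that:*

* *every component of $S$ meets $\hat R_+$;*
* *each of $\partial_\pm S=S\cap\hat R_\pm$ is non-empty and has connected complement in $\hat R_\pm$;*
* *decomposing $\hat M$ along $S$ gives a product extension of a stably non-vanishing balanced sutured manifold $M'$.*

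*Then $e_RI(Y,w)\neq0$.*

*Proof.* We first describe a way to modify $S$. Let $Q\subset\hat R_+$ be a connected subsurface bounded by $\partial_+S$ and one further circle $c$. We require $Q$ to lie on the side of $\partial_+S$ for which the orientations of $S$ and $Q$ fit together. Attach a collar $\hat R_+\times[0,1]$ to $\hat M$. Extend $S$ by the graph of a function $Q\to[0,1]$ that equals $0$ exactly on $\partial_+S$ and $1$ exactly on $c$.

The new boundary $c$ is homologous to the old one, so it is non-separating. Apart from collars, the decomposed manifold gains only the region above the graph. That region is a product over $Q$, attached along the sutures coming from $\partial_+S$. So the hypotheses are preserved. The same construction works at $\hat R_-$.

First take $Q$ to be one-sided collars of the components of $\partial_+S$, joined by bands into a connected planar surface. This is possible because $\hat R_+\setminus\partial_+S$ is connected. Do the same at $\hat R_-$. Now $S$ is connected and has one boundary circle on each side, so $\chi(S)$ is even.

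Next repeatedly take $Q$ of genus one, lowering $\chi(S)$ by 2 each time. For any sufficiently large $k\equiv1\pmod N$, we can thus arrange that
$$\chi(S)=(k-1)\chi(R).$$

By Corollary 4.2(1) we may reglue along $R$. Do this so that $S$ closes up to an oriented surface $\bar S$. The curve $\bar S\cap R$ is non-separating in $R$, so a further regluing by a gauge transformation makes $w\cdot\bar S=(k-1)d$.

Let $F$ be the oriented double-curve sum of $R$ and $\bar S$. It is the union of $R$ minus an annulus and a copy of $S$. Hence $R$ and $F$ satisfy the hypotheses of Proposition 5.1.

The decomposition of $\hat M$ along $S$ has exactly two sutures. Cutting $Y$ along $F$ gives this decomposition with its two suture annuli joined to each other. So $(Y,F)$ is a closure of $M'$. Its auxiliary surface is connected, because each component of the extension surface $B'$ meets one of the two sutures. It contains all the genus-one pieces $Q$, so its genus tends to infinity with $k$.

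For large $k$ we therefore have $e_FI(Y,w)\ne0$. Proposition 5.1 gives $e_RI(Y,w)\neq0$. ∎

*Proof of Theorem C.* Products are stably non-vanishing, by Corollary 4.2(2) and Proposition 4.3.

Suppose that $M$ decomposes along a good surface $S_0$ into a stably non-vanishing $M'$. The boundary of $S_0$ crosses the sutures equally often in each direction. Pair the crossings in opposite directions. If the genus of $B$ is large enough, the pairs can be joined by disjoint arcs in $B$ whose union $\alpha$ has connected complement. Put
$$S=S_0\cup(\alpha\times[-1,1])\subset\hat M .$$

Since $S_0$ is good, $\partial S_0$ meets $R_\pm$ only in arcs. So every component of $R_\pm\setminus\partial S_0$ reaches the sutures and is attached to $B\setminus\alpha$. Thus $\hat R_\pm\setminus\partial_\pm S$ is connected.

Decomposing $\hat M$ along $S$ gives $M'$ with a product attached along part of its sutures. The base of this product is $B$ cut along $\alpha$, which is connected and has free boundary along the copies of $\alpha$. After adding a collar of the sutures of $M'$ to the base, this is a product extension of $M'$. By Lemma 6.1, $M$ is stably non-vanishing.

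Induction on the length of a hierarchy now shows that every taut balanced $M$ is stably non-vanishing. Finally, take an arbitrary closure of $M$. Apply Lemma 6.1 with $M'=M$ and $S=c\times[-1,1]$, where $c\subset B$ is a non-separating circle. ∎

## 7. Knots: proof of Theorem A

The eigenvalues of $\mathcal C_{lN}$ form $l$ rotated copies of the eigenvalues of $\mathcal C_N$. So a representation of rank $N$ gives one of rank $lN$, by summing $l$ twists of it by characters. Since the case $N=2$ is known [KM2], we may assume that $N$ is an odd prime.

Passing to the prime summand containing the boundary, we may also assume that the knot exterior $E$ is irreducible. Let $\Sigma_K$ be a Seifert surface of minimal genus $g\ge1$.

Let $T_0$ be a one-holed torus with basis curves $a,b$. Form
$$Z=E\cup(S^1\times T_0),$$
matching $S^1$ with the meridian $m$ and $\partial T_0$ with the longitude $\lambda$. Put $S=\Sigma_K\cup T_0$ and $T=S^1\times a$, and let $w$ be dual to $b$. Then $w\cdot S=0$, and we orient $T$ so that $w\cdot T=1$.

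The pair $(Z,S)$ is a closure of the taut sutured manifold obtained by cutting $E$ along $\Sigma_K$. A Dehn twist along $T$ in the $S^1$ direction takes $S$ to a surface $R$ with $[R]=[S]+[T]$. So $(Z,R)$ is also such a closure, and $w\cdot R=1$. By Theorem C,
$$e_RI(Z,w)\neq0.\tag{2}$$

Assume, for a contradiction, that every representation $\rho:\pi_1E\to SU(N)$ with $\rho(m)\in\mathcal C_N$ is abelian.

*Step 1: $\dim I(Z,w)\le N$.* A critical point is a conjugacy class of triples consisting of a representation $\rho:\pi_1E\to SU(N)$ and matrices $A,B\in SU(N)$ with
$$[\rho(m),A]=\zeta^{\pm1},\qquad[\rho(m),B]=1,\qquad[A,B]=\rho(\lambda).$$
The sign is fixed by conventions. The first equation has a unique solution $(\rho(m),A)$ up to conjugacy; it is irreducible and has $\rho(m)\in\mathcal C_N$ [BH, Theorem 4.1]. So $\rho$ is abelian, $\rho(\lambda)=1$, and $B$ is central. There are exactly $N$ critical points.

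Each is pulled back from $T^3$ by a degree-one map that collapses $E$ to a solid torus. On $E$, the complexified adjoint local system is a sum of characters $m\mapsto\zeta^j$. Since $N$ is prime and the Alexander polynomial has $\Delta_K(1)=\pm1$, we have $\Delta_K(\zeta^j)\neq0$ for all $j$. So the collapse induces an isomorphism on twisted cohomology over $E$, and by Mayer–Vietoris also over $Z$.

On $T^3$ the local system is a sum of non-trivial characters, so its cohomology vanishes. All the critical points are therefore non-degenerate, and (F1) gives the bound.

*Step 2: $\mu_r(S)=0$ for all $r$, and $\varepsilon(S)=1$.* The operator $\eta=\varepsilon(T)$ has degree $-4$ and satisfies $\eta^N=1$. By (2) and Step 1, $I(Z,w)$ therefore consists of $N$ one-dimensional graded pieces, in degrees congruent modulo 4, which $\eta$ permutes cyclically. In particular $\eta$ has $N$ distinct eigenvalues.

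For even $r$, the operator $\mu_r(S)$ has degree 2 modulo 4, so it vanishes.

Choose a diffeomorphism of $T_0$ that is the identity near the boundary and acts as $-1$ on homology. It extends to a diffeomorphism of $Z$ that preserves $[S]$ and reverses $[T]$ and $w$. Composing with dualisation gives an automorphism $\Theta$ of $I(Z,w)$ with
$$\Theta\eta\Theta^{-1}=\pm\eta,\qquad\Theta\mu_r(S)\Theta^{-1}=(-1)^r\mu_r(S),\qquad\Theta\varepsilon(S)\Theta^{-1}=\pm\varepsilon(S)^{-1}.$$

The first sign is $+$, because $\eta^N=1$ and $N$ is odd. So $\Theta$, $\mu_r(S)$ and $\varepsilon(S)$ are all diagonal in the eigenbasis of $\eta$, and they commute. It follows that $\mu_r(S)=0$ for odd $r$, and that $\varepsilon(S)^4=1$. Also $\varepsilon(S)^N=\varepsilon(R)^N\eta^{-N}=1$. Hence $\varepsilon(S)=1$.

*Step 3: the contradiction.* By Step 2, $\mu_r(R)=\mu_r(T)$ and $\varepsilon(R)=\varepsilon(T)$. Let $R'$ be $T$ with $g$ trivial handles added. It has the same genus and degree as $R$, so (1) gives $e_R=e_{R'}$. But $e_{R'}=0$ by Corollary 4.2(3), contradicting (2). ∎

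## 8. Flat bundles: proof of Theorem B

**Proposition 8.1.** *If $Y$ is closed and irreducible, then every $PU(N)$ bundle over $Y$ admits a flat connection.*

*Proof.* Since $H^3(Y;\mathbb Z)$ is torsion-free, the bundle is the projectivisation of $w\oplus\mathbb C^{N-1}$ for some $w$.

Suppose first that $w$ is admissible. We follow the strategy of [KM1]. Since $b_1(Y)>0$, the manifold $Y$ has a taut foliation [Ga]. By [KM1, Proposition 15], it embeds in a closed symplectic 4-manifold $X$ with $b^+(X)>1$ such that $H^2(X;\mathbb Z)\to H^2(Y;\mathbb Z)$ is onto. (If the foliation is only $C^0$, the contact approximation used there is supplied by [Bo, KR].)

Perturb and rescale the symplectic form so that its class is $N$ times an integral class. By [Do] and [Sm, Theorem 3.10], $X$ has a Lefschetz pencil of genus $g\ge3$ with irreducible fibres, dual to a multiple of this class. We may take $Y$ disjoint from the base points.

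Blowing up the base points gives a Lefschetz fibration $\tilde X\to S^2$ whose fibre class $F$ restricts to zero modulo $N$ on $Y$. Extend $w$ over $\tilde X$, and add a multiple of an exceptional section so that $w\cdot F=1$.

The complement of a neighbourhood of a fibre is built from $D^2\times F$ by Lefschetz cobordisms. By Propositions 4.1 and 4.3, its relative invariant in $V_{g,1}$ is non-zero. By (F3), it pairs non-trivially with one of the spanning elements of $V_{g,1}$. Thus
$$D_{\tilde X,\,w+jF}(a)\neq0\qquad\text{for some }j\text{ and }a.$$

The restriction of $w+jF$ to $Y$ defines the given $PU(N)$ bundle. Suppose that this bundle had no flat connection, and stretch the neck along $Y$. By Uhlenbeck compactness, all instanton moduli spaces up to any fixed energy would be empty for a long neck, and would stay empty under small perturbations. The invariant above would then vanish. This settles the admissible case.

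If $w$ is torsion, it is itself flat. Otherwise write $w=kw_0+t$, where $t$ is torsion and $w_0$ has degree 1 on some surface. Put $l=\gcd(k,N)$. Take $l$ bundles of rank $N/l$: one with first Chern class $(k/l)w_0+t$, and the others with $(k/l)w_0$. Each is admissible or of rank one, so each has a projectively flat connection. Their real first Chern classes agree, so their central curvatures can be chosen equal. The direct sum is then projectively flat, of rank $N$ and first Chern class $w$. ∎

*Proof of Theorem B.* The condition is necessary because spheres are simply connected.

For sufficiency, recall that $G$-bundles over $Y$ are classified by
$$H^2(Y;\pi_1G)\cong H_1(Y;\mathbb Z)\otimes\pi_1G.$$
This group is additive under connected sum, and representations of the summands combine over the free product. The hypothesis makes the bundle trivial on every $S^1\times S^2$ summand. So we may assume that $Y$ is irreducible.

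The group $G$ contains a connected semisimple subgroup $H$ of maximal rank whose simple factors all have type $A$. Indeed, by [BdS] we have
$$B_n\supset D_n,\quad C_n\supset A_1^n,\quad G_2\supset A_2,\quad F_4\supset A_2^2,\quad E_6\supset A_2^3,\quad E_7\supset A_7,\quad E_8\supset A_8,$$
and $D_n$ contains a product of copies of $D_2=A_1^2$ and $D_3=A_3$ of total rank $n$.

Since $H$ contains a maximal torus, $\pi_1H\to\pi_1G$ is onto. So the bundle reduces to $H$. An $H$-bundle is flat exactly when the associated bundle with group $H/Z(H)=\prod PU(n_i)$ is flat, and Proposition 8.1 applies to each factor. ∎

## 9. Links: proof of Theorem D

*Proof of (i).* A splitting sphere is homologous to the sum of the boundary tori on one side, so the condition is necessary.

For the converse, the link group is the free product of the groups of the non-split pieces of $L$, so we may assume that $L$ is non-split. If $L$ is a knot, its label is zero and an abelian representation suffices.

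Otherwise the exterior $E$ is irreducible with incompressible boundary. Let $B$ have genus one and $n$ boundary circles, and glue $S^1\times B$ to $E$ so that the circle fibres are meridians. The resulting closed manifold is irreducible. Let $T=S^1\times c$, where $c\subset B$ is non-separating.

Choose a $PU(N)$ bundle with obstruction $a_i$ on the $i$th boundary torus of $E$ and $1$ on $T$. It is flat by Proposition 8.1. The obstruction on $T$ forces the holonomy of the circle fibre into the image of $\mathcal C_N$, by [BH, Theorem 4.1]. Now restrict to $E$. ∎

*Proof of (ii).* This part uses no Floer theory. Put $G=SU(N)$. The labels are $(d,N-d)$ with $d$ coprime to $N$.

Write $L$ as the closure of a $k$-strand braid with permutation $s$. The twisted braid action of [BH] is a map $\phi:G^k\to G^k$ that preserves the product of the coordinates and has the form
$$\phi(X)_i=\epsilon_iU_iX_{s(i)}U_i^{-1}.$$
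Here the $U_i$ are words in $X$, and the central elements $\epsilon_i$ have product $\zeta^{\pm d}$ over each cycle of $s$. Every fixed point is irreducible and lies in $\mathcal C_N^k$ [BH, Propositions 2.2 and 3.1].

By definition, $h_{N,a}(L)$ is the intersection number of the diagonal and the graph of $\phi$ in the space $\hat H$ of conjugacy classes of irreducible pairs $(X,X')\in\mathcal C_N^k\times\mathcal C_N^k$ with equal products.

*Removing the conjugacy condition.* Define $\tilde H$ in the same way, with $G$ in place of $\mathcal C_N$. Conjugacy classes in $G$ are parametrised by a simplex $\mathfrak a$, whose barycentre is $\mathcal C_N$ and whose vertices are permuted cyclically by the centre. So $\phi$ covers an affine map of $\mathfrak a^k$ whose only fixed point is the barycentre.

The projection $\tilde H\to\mathfrak a^k\times\mathfrak a^k$ has central fibre $\hat H$, and it is a submersion along this fibre by the proof of [BH, Proposition 3.2]. There the diagonal and the graph submerse onto the diagonal and graph in the base, which meet transversally in one point. Hence the intersection numbers in $\hat H$ and $\tilde H$ agree up to sign.

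Fix an index $i_0$ belonging to $\ell_2$. A pair with equal products is determined by $X$ and the elements $X_i'X_i^{-1}$ for $i\ne i_0$. So $\pm h_{N,a}(L)$ is the intersection number counting conjugacy classes of solutions of
$$\phi(X)_iX_i^{-1}=1\qquad(i\neq i_0).$$

*Changing the presentation.* This count is unchanged if one word is multiplied by a conjugate of another, since that is an equivariant change of coordinates on the target. It is also unchanged, up to sign, if we add a new variable and an equation defining it.

Choose an index $i_1$ belonging to $\ell_1$. Substituting around its cycle replaces the $i_1$th equation by $\zeta^d[U,X_{i_1}]=1$, where $U$ is the product of the $U_i$ along the cycle. The word $U$ represents a longitude of $\ell_1$, so its total exponent in the variables of $\ell_2$ is $\pm\operatorname{lk}(\ell_1,\ell_2)$.

Add a variable $X_0$ and the equation $X_0=U$. The commutator equation becomes $\zeta^d[X_0,X_{i_1}]=1$. Its solutions in $G^2$ form a single free $PU(N)$ orbit [BH, Theorem 4.1 and Remark 4.2], which is cut out transversally because it is irreducible. Fix a point of this orbit.

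The count is now, up to sign, the degree of the map $G^{k-1}\to G^{k-1}$ given by the remaining $k-1$ words in the remaining $k-1$ variables. By Gerstenhaber and Rothaus [GR], this degree is the determinant of the matrix of exponent sums, raised to the power $\operatorname{rank}G=N-1$.

After abelianising, the remaining equations of $\ell_1$ eliminate the variables of $\ell_1$, and those of $\ell_2$ identify the variables of $\ell_2$ with each other. What is left is the equation $X_0=U$. So the determinant is $\pm\operatorname{lk}(\ell_1,\ell_2)$. ∎
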